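# A Castelnuovo theorem for non-compact curves in $\mathbb C^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a holomorphic automorphism of $\mathbb C^2$ which fixes every point of a complex curve of positive genus is the identity. Consequently, a closed irreducible curve of finite positive genus is preserved by only *finitely* many automorphisms. No growth condition is imposed on the curve or on the automorphisms.

## 0. Introduction and basic notation

**0.1.** By a *curve* we mean a closed analytic subset of $\mathbb C^2$ of pure dimension 1. Its singularities and its behaviour at infinity are arbitrary. An irreducible curve $C$ has an entire *determining function* $P$, which generates its ideal. In particular, $dP\ne0$ on the regular part $C_{\rm reg}$.

The *genus* of $C$ is that of its normalization $\widetilde C$, and may be infinite. It is positive exactly when $C_{\rm reg}$ contains a *handle*, that is, two simple loops meeting at a single point and crossing there transversally. A handle can be moved off any discrete set.

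**0.2.** The local structure of the space of non-compact curves on a complex surface was described by Shevchishin [Sh]. In the case of $\mathbb C^2$, the infinite-dimensional group $\operatorname{Aut}(\mathbb C^2)$ of holomorphic automorphisms acts on this space. We study the stabilizers
$$\operatorname{Aut}(\mathbb C^2,C):=\{\Phi\in\operatorname{Aut}(\mathbb C^2):\Phi(C)=C\}.$$

In genus zero they can be very large. Let $g$ and $h\not\equiv0$ be entire functions of one variable. The automorphism
$$(x,y)\longmapsto\Bigl(x,\;y+\bigl(y\,h(x)-1\bigr)\frac{e^{g(x)h(x)}-1}{h(x)}\Bigr)$$
fixes every point of the curve $y\,h(x)=1$. This curve is a copy of $\mathbb C$ with an arbitrary discrete set removed.

**0.3.** A single handle excludes such behaviour.

**Main Theorem.** *Let $C\subset\mathbb C^2$ be an irreducible curve of positive genus. A holomorphic automorphism of $\mathbb C^2$ which fixes every point of $C$ is the identity. The group $\operatorname{Aut}(\mathbb C^2,C)$ acts faithfully and properly discontinuously on $\widetilde C$, and it is finite if the genus of $C$ is finite.*

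**0.4.** Some consequences are given in Section 5. For example, all curves of periodic points of an automorphism of infinite order have genus zero, and an automorphism is determined by its restriction to any bordered curve with a handle.

The model for the statement is Castelnuovo's theorem on Cremona transformations fixing a curve of genus at least two, see [BPV]. For polynomial automorphisms, our assertion on fixed curves follows from the classification in [FM], and the stabilizers of algebraic curves are described in [BS]. For algebraic $C$, holomorphic automorphisms can be treated by the logarithmic Kodaira dimension of the complement [Sa]. Holomorphic flows were studied by Suzuki [Su]. Specially constructed transcendental sets with rigidity properties appear in [RR] and [BF].

These methods do not apply when both $C$ and $\Phi$ are arbitrary. There is no compactification, and $\Phi$ need not be a product of elementary maps [AL]. We know of no earlier restriction on the genus of a fixed curve of a general automorphism.

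**0.5.** The proof constructs Hilbert spaces of holomorphic functions on which $\Phi$ acts unitarily.

In Section 1 a handle yields holomorphic 2-forms with a pole of fractional order $1-\varepsilon$ along $C$. This is suggested by the classical relation between the genus of a branch curve and the signature of cyclic coverings, cf. [Ro]. For a transcendental curve the relevant cohomology classes may exist only as formal series in $\varepsilon$. We absorb the error by a very small weight.

In Section 2 two such forms and the Poincaré metric of a foliation give a volume form of negative Ricci curvature, in the spirit of [CG] and [Br]. In Section 3 the weight is taken from a Monge–Ampère equation, and this volume form prevents its solutions from degenerating. Section 4 produces $\Phi$-invariant meromorphic functions. If $\Phi$ had infinite order, they would map $\mathbb C^2$ to a Riemann surface in which the handle survives.

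**0.6.** We write $B_r$ for the ball of radius $r$ about the origin. Integrals over subsets of $\mathbb C^2$ are taken with respect to Lebesgue measure $dV$ unless another measure is indicated. Plurisubharmonic (psh) functions are not identically $-\infty$.

For such a function $u$, let $(u_{j\bar k})$ be the density of the absolutely continuous part of its complex Hessian, and put $D(u):=\det(u_{j\bar k})$. We use four standard facts.

**(A)** The inequality $D(u)\ge F\ge 0$ a.e. is equivalent to the system of distributional inequalities
$$\tfrac12\sum H_{jk}\,\partial_j\bar\partial_ku\ge\sqrt F,$$
where $H$ runs over the positive Hermitian matrices of determinant 1.

**(B)** For $c>0$, the psh solutions of $D(u)\ge ce^u$ in a ball are locally uniformly bounded above. Indeed, by (A) and Jensen's inequality the condition survives mollification. One then applies the maximum principle with $-3\log(r^2-|z|^2)+\text{const}$.

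**(C)** On a connected open set, consider the psh functions $u\le0$ whose supremum on a fixed compact set is at least a fixed constant. They form a compact family in $L^1_{\rm loc}$. On each compact subset the masses of $\Delta u$ are uniformly bounded, and so are the integrals of $e^{-cu}$ for some $c>0$. The last assertion is the uniform form of Skoda's theorem [Ze].

**(D)** Let $q,\psi$ be psh near a closed ball, with $\psi$ smooth and $q<\psi$ on the boundary sphere. Let $S$ be the subset of the ball where $q\ge\psi$. Then
$$\int_SD(q)\le\int_SD(\psi).$$
To see this, take smooth psh functions $q_\nu>q$ decreasing to $q$, obtained by mollifying and adding $1/\nu$. The sets $\{q_\nu>\psi\}$ decrease to $S$ and eventually avoid the sphere. Apply the comparison principle [BT] on them. Since $D(q_\nu)\to D(q)$ a.e., Fatou's lemma gives the assertion.

In Sections 1–4, $C$ is an irreducible curve of positive genus with determining function $P$.

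## 1. The situation near a handle

**1.1.** Choose closed real 1-forms $\varphi_1,\varphi_2$ with compact support in $C_{\rm reg}$, dual to the loops of a handle, such that $\int_C\varphi_1\wedge\varphi_2=1$. Put $\varphi:=\varphi_1+i\varphi_2$ and $\Sigma:=\operatorname{supp}\varphi$. Since $\int_Ci\varphi\wedge\bar\varphi>0$, we have
$$\int_C|\varphi^{1,0}|^2\,dA>\int_C|\varphi^{0,1}|^2\,dA,\tag{1.1}$$
where $dA$ is the area element.

Let $\pi$ be the orthogonal projection of a thin tube onto a neighbourhood of $\Sigma$ in $C$. Multiply $\pi^*\varphi$ by a cut-off function of the distance to $C$. This gives a compactly supported form $\tilde\varphi$ on $\mathbb C^2$ which is closed near $C$. At points of $C$, the covector $\tilde\varphi^{1,0}$ is orthogonal to $dP$.

Put $U:=\mathbb C^2\setminus C$, $\theta:=dP/P$, and $\beta_{-1}:=-d\tilde\varphi$.

**1.2. Lemma.** *There exist smooth 2-forms $\beta_0,\beta_1,\dots$, each with compact support in $U$, such that $d\beta_k=-\theta\wedge\beta_{k-1}$.*

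**1.3. Proof.** By duality, $H^1(U,\mathbb C)$ is the Borel–Moore homology group of $C$ in degree 2. As $C$ is irreducible, it is one-dimensional and spanned by $\theta$.

Suppose $\beta_{k-1}$ has been constructed. The form $\theta\wedge\beta_{k-1}$ has compact support in $U$. It is closed, because $d\beta_{k-1}$ is zero or divisible by $\theta$. Its product with $\theta$ vanishes. By Poincaré duality its class in $H^3_c(U,\mathbb C)$ is zero. $\square$

**1.4.** Fix an integer $l\ge1$ and put $N:=l+5$. Let $K$ be the union of the supports of $\tilde\varphi,\beta_0,\dots,\beta_{N-1}$. Then $K\cap C=\Sigma$. Fix a ball $B\supset K$ about the origin, with dilates $2B,3B,\dots$, and a number $m_0\ge0$.

The constants implied in $\lesssim$ and $\gtrsim$ may depend on these choices, and on nothing else.

**1.5. Proposition.** *The following holds for all sufficiently small $\varepsilon>0$, with $\delta:=\varepsilon^{l+7}$. Let $G\supset3B$ be any ball and $\psi$ any smooth psh function on $\overline G$ such that*
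$$\sup_{3B}\psi\le m_0,\qquad \sup_B\psi\ge-\frac1\varepsilon,\qquad D(\psi)\ge\frac{\varepsilon^l}{(1+|z|^2)^3}.\tag{1.2}$$
*Put $w:=\delta(\psi-m_0)$. Then there exist holomorphic functions $A_1,A_2$ on $G$ with*
$$\int_G|A_j|^2|P|^{2j\varepsilon-2}e^{-w}\lesssim\frac1\varepsilon,\qquad\sup_\Sigma|A_j|\gtrsim1.\tag{1.3}$$

**1.6. Proof.** Let $t$ be $\varepsilon$ or $2\varepsilon$. Put $d\mu:=|P|^{2t-2}dV$, and denote the norm of $L^2(\mu)$ by $\|\cdot\|_\mu$. Near $\Sigma$, the coarea formula shows that $t\,d\mu$ converges weakly to $\pi|dP|^{-2}dA$ on $C$ as $t\to0$. In particular, $\mu(K)\lesssim1/\varepsilon$.

*Step 1. An approximate solution.* Put $\beta:=\sum_{k=0}^{N-1}t^k\beta_k$ and
$$\Theta:=dP\wedge\tilde\varphi+P\beta.$$
This is a smooth form supported in $K$. By Lemma 1.2,
$$d\Theta=(1-t)\,dP\wedge\beta+t^N\,dP\wedge\beta_{N-1}.\tag{1.4}$$

Write $\Theta^{2,0}=a\,dz_1\wedge dz_2$ and $\Theta^{1,1}=\sum b_{jk}\,dz_j\wedge d\bar z_k$, with $|b|^2:=\sum|b_{jk}|^2$. The coefficients are bounded in $C^1$ uniformly in $t$. On $C$ we have $|a|=|dP||\varphi^{1,0}|$ and $|b|=|dP||\varphi^{0,1}|$. Hence (1.1) gives
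$$\|a\|_\mu+\|b\|_\mu\lesssim\varepsilon^{-1/2},\qquad\|a\|_\mu-\|b\|_\mu\gtrsim\varepsilon^{-1/2}.\tag{1.5}$$

For $0<s\le\varepsilon^N$ put $f:=(1-t)\log(|P|^2+s)$. This function is smooth and psh, and $e^{-f}dV\le d\mu$. Since $dP\wedge dP=0$,
$$\partial f\wedge\Theta^{1,1}=(1-t)\frac{|P|^2}{|P|^2+s}\,dP\wedge\beta^{1,1}.$$
Recall that $\beta$ is supported in a fixed compact subset of $U$. With $\nabla_j:=\partial_j-\partial_jf$, the $(2,1)$-part of (1.4) therefore reads
$$\bar\partial_ka=\nabla_2b_{1k}-\nabla_1b_{2k}+r_k,\qquad\operatorname{supp}r\subset K,\quad\|r\|_\mu\lesssim\varepsilon^N.\tag{1.6}$$

*Step 2. The effect of the weight.* Put $x:=\varepsilon(m_0-\psi)$, which is non-negative on $3B$. By (1.2) and (C), there is a fixed $c>0$ such that
$$\int_{2B}\Delta\psi\lesssim\frac1\varepsilon,\qquad\int_Be^{cx}\lesssim1.\tag{1.7}$$
As $-w=\varepsilon^{l+6}x$, on $K$ we have
$$(e^{-w}-1)^2\le w^2e^{-2w}\lesssim\varepsilon^{2l+10}e^{c\varepsilon x/3}.$$

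Apply Hölder's inequality with exponents $3/\varepsilon$ and $p:=(1-\varepsilon/3)^{-1}$. Since $(1-t)p\le1-2\varepsilon/3$, we have $\int_K|P|^{(2t-2)p}\lesssim1/\varepsilon$. Thus
$$\Bigl(\int_K(e^{-w}-1)^2\,d\mu\Bigr)^{1/2}\lesssim\varepsilon^{l+9/2}.\tag{1.8}$$

*Step 3. Estimates for test forms.* We work on $G$ with the weight $e^{-f-w}$. Let $u=\sum u_k\,d\bar z_k$ be smooth on $\overline G$ and belong to the domain of $\bar\partial^*$. Put $E^2:=\|\bar\partial u\|^2+\|\bar\partial^*u\|^2$. The Morrey–Kohn–Hörmander formula [Hö, §2.1] gives
$$\int_G\Bigl(\sum|\bar\partial_ju_k|^2+\delta\sum\psi_{j\bar k}u_j\bar u_k\Bigr)e^{-f-w}\le E^2.\tag{1.9}$$
We shall use both terms on the left.

On $2B$ we have $w\le0$ and $e^{-f}\gtrsim1$. The smaller eigenvalue of $(\psi_{j\bar k})$ is at least its determinant divided by its trace. By the Cauchy–Schwarz inequality, (1.2) and (1.7),
$$\int_{2B}|u|\lesssim\bigl(\delta^{-1}\varepsilon^{-l-1}\bigr)^{1/2}E=\varepsilon^{-l-4}E.$$

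Hörmander's existence theorem on $2B$, with the weight $f+|z|^2$, provides functions $v_k$ such that
$$\bar\partial v_k=\bar\partial u_k,\qquad\int_{2B}|v_k|^2e^{-f}\lesssim E^2.$$
The functions $u_k-v_k$ are holomorphic, so on $B$ they are bounded by a constant times $\varepsilon^{-l-4}E$. Consequently,
$$\Bigl(\int_K|u|^2e^{-f}\Bigr)^{1/2}\lesssim\varepsilon^{-l-9/2}E.\tag{1.10}$$

Now write
$$\langle\bar\partial a,u\rangle=\int_K\sum\bar\partial_ka\;\bar u_k\,e^{-f}+\int_K\sum\bar\partial_ka\;\bar u_k\,(e^{-w}-1)e^{-f}.$$
By (1.8) and (1.10), the modulus of the second integral is $\lesssim E$. In the first, substitute (1.6) and integrate by parts. The terms containing $b$ contribute at most $\|b\|_\mu E$, by (1.9) and because $w\le0$ on $K$. The term containing $r$ contributes $\lesssim E$. Altogether,
$$|\langle\bar\partial a,u\rangle|\le\bigl(\|b\|_\mu+O(1)\bigr)E.\tag{1.11}$$

*Step 4. The holomorphic function.* Smooth forms are dense for the graph norm of $(\bar\partial,\bar\partial^*)$, see [Hö, §2.1]. So (1.11) and the usual duality argument give a solution of $\bar\partial h=\bar\partial a$ of norm at most $\|b\|_\mu+O(1)$.

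The holomorphic functions $a-h$ are locally bounded as $s\to0$. Passing to a subsequence and using Fatou's lemma, we obtain a holomorphic function $A$ on $G$ with
$$\Bigl(\int_G|a-A|^2e^{-w}d\mu\Bigr)^{1/2}\le\|b\|_\mu+O(1).\tag{1.12}$$
Together with (1.5) and (1.8), this proves the first inequality of (1.3). It also follows that $|A|+|dA|\lesssim\varepsilon^{-1/2}$ on $2B$.

Let $K':=K\cap\{|P|<\varepsilon\}$. The integral of $|a|^2d\mu$ outside $K'$ is $O(\log(1/\varepsilon))$. Hence (1.5) and (1.12) imply $\int_{K'}|A|^2d\mu\gtrsim1/\varepsilon$. Therefore $|A|\gtrsim1$ at some point of $K'$. That point lies within $O(\varepsilon)$ of $\Sigma$, and the bound on $dA$ gives $\sup_\Sigma|A|\gtrsim1$. $\square$

## 2. The volume form of a pair of functions

**2.1.** Let $G$ be a ball or $\mathbb C^2$, and let $\xi\not\equiv0$ be a holomorphic vector field on $G$. Its *orbits* are the leaves of the foliation it defines on $G\setminus\{\xi=0\}$.

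For $\xi(z)\ne0$, let $\varrho(z)$ be the length of $\xi(z)$ in the Poincaré metric of its orbit. The metric on the disc is normalized as $|d\zeta|/(1-|\zeta|^2)$. On non-hyperbolic orbits we put $\varrho=0$.

We use the following theorem, which combines results of Ilyashenko and Yamaguchi; see [Br, §2]. *For a nowhere vanishing holomorphic vector field on a connected Stein manifold, the logarithm of its Poincaré length along the orbits is psh or identically $-\infty$.*

**2.2. Lemma.** *Suppose $\varrho\not\equiv0$. Then $\log\varrho^2$ extends to a psh function on $G$, and*
$$\sum(\log\varrho^2)_{j\bar k}\,\xi_j\bar\xi_k=2\varrho^2\quad\text{a.e.}\tag{2.1}$$
*If $\xi(z)\ne0$ and the trajectory of $z$ exists for all complex times of modulus less than $r$, then $\varrho(z)\le1/r$.*

**2.3. Proof.** The last assertion is the Schwarz lemma.

The hypersurface
$$G^*:=\{(z,\eta)\in G\times\mathbb C^2:\ \eta\cdot\xi(z)=1\}$$
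is a Stein manifold and an affine bundle over $G\setminus\{\xi=0\}$. It is preserved by the system
$$\dot z=\xi(z),\qquad\dot\eta=-\eta\cdot\xi'(z).$$
The second equation is linear, so the orbits of this system are unramified coverings of the orbits of $\xi$. The two Poincaré lengths therefore agree.

By the quoted theorem, $\log\varrho$ is psh outside $\{\xi=0\}$. By the last assertion of the lemma it is locally bounded above on $G$, so it extends.

On a hyperbolic orbit with time coordinate $\tau$, the curvature equation is $\partial_\tau\bar\partial_\tau\log\varrho^2=2\varrho^2$. The other orbits fill a set of measure zero. Fubini's theorem in flow boxes gives (2.1). $\square$

**2.4.** Let $0<\varepsilon<1/2$. Let $A_1,A_2$ be holomorphic on $G$, with $A_1A_2\ne0$ at some point of $C_{\rm reg}$. Define
$$\sigma=\sigma_1dz_1+\sigma_2dz_2:=\varepsilon A_1A_2\,dP+P\,(A_1\,dA_2-A_2\,dA_1).$$
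Let $\varrho$ correspond to the field $\xi:=(\sigma_2,-\sigma_1)$, and put
$$Q:=|A_1|^2+|P|^{2\varepsilon}|A_2|^2,\qquad q:=\tfrac14\log(Q\varrho^2),\qquad J:=\varrho^2Q^{-2}|P|^{2\varepsilon-2}.$$

**2.5. Lemma.** *i) There is a positive continuous function $\kappa$ on $C_{\rm reg}$, depending only on $P$, such that*
$$\varrho\ge\kappa\,\varepsilon\,|A_1A_2|\quad\text{on }C_{\rm reg}\cap G.$$
*Where $A_1A_2\ne0$, the restriction of $\log\varrho^2$ to $C_{\rm reg}$ is smooth and strictly subharmonic.*

*ii) The function $q$ is psh on $G$, and $D(q)\ge J/8$ a.e.*

**2.6. Proof.** The derivative $\xi(P)$ is divisible by $P$, and on $C$ we have $\xi=\varepsilon A_1A_2\,(\partial_2P,-\partial_1P)$. Thus an orbit meeting $C$ is an open subset of $C_{\rm reg}$. The surface $C_{\rm reg}$ is non-compact and has a handle, so it is hyperbolic. Monotonicity of the Poincaré metric and the curvature equation give i). In particular Lemma 2.2 applies, and $q$ is psh.

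Outside $C$, a local branch of $P^\varepsilon$ satisfies
$$A_1\,d(P^\varepsilon A_2)-P^\varepsilon A_2\,dA_1=P^{\varepsilon-1}\sigma.$$
Hence the Hessian of $\log Q$ is a.e. the matrix $|P|^{2\varepsilon-2}Q^{-2}(\sigma_j\bar\sigma_k)$. For every non-negative Hermitian matrix $H$ and every $c\ge0$,
$$\det\bigl(H_{j\bar k}+c\,\sigma_j\bar\sigma_k\bigr)=\det H+c\sum H_{j\bar k}\,\xi_j\bar\xi_k.$$
Take for $H$ the Hessian of $\log\varrho^2$. By (2.1), $D(4q)\ge2J$, which is ii). $\square$

## 3. Globalization

**3.1. Theorem.** *There exist $\varepsilon,\delta\in(0,1/2)$, a psh function $\psi$ on $\mathbb C^2$, and entire functions $A_1,A_2$, neither vanishing identically on $C$, such that*
$$D(\psi)\ge e^\psi|P|^{2\varepsilon-2}\quad\text{a.e.},\tag{3.1}$$
$$\int_{\mathbb C^2}|A_j|^2|P|^{2j\varepsilon-2}e^{-\delta\psi}<\infty,\qquad j=1,2.\tag{3.2}$$

**3.2. Proof.** We first fix the data of 1.4. The order of the choices matters, because $K$ depends on $l$.

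Choose a connected open set $\Sigma'$ with $\Sigma\subset\Sigma'\Subset C_{\rm reg}$. By compactness of families of subharmonic functions, there is an integer $M_0\ge1$ with the following property. If $g_1,g_2\le1$ are subharmonic on $\Sigma'$ and $\sup_\Sigma g_j\ge-1$, then $g_1+g_2\ge-M_0$ at some point of $\Sigma'$. Put
$$M:=4M_0+5,\qquad l:=M+5.$$

Now $K$ is determined. Choose $B$ to contain $K$ and all unit balls centred on $\Sigma'$. By (B), choose $m_0\ge0$ which bounds above on $3B$ every psh solution of $D(u)\ge e^u/(1+|P|^2)$ in $4B$.

Finally, fix a smooth convex non-decreasing function $k$ on $\mathbb R$ with $k=0$ on $(-\infty,1]$, $k(4)>0$ and $k(9)=1$. The number $\varepsilon_0$ below is taken sufficiently small in terms of these data.

**3.3.** Let $R$ be large. Choose a smooth function $0\le\chi_R\le1$ supported in $B_R$ and equal to 1 on $B_{R/2}\supset4B$. For $T\ge0$ and $0<\varepsilon\le\varepsilon_0$, consider on $G:=B_{3R}$ the problem
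$$D(\psi)=e^\psi\chi_R\Bigl(|P|^2+\frac1R\Bigr)^{\varepsilon-1}+\frac{\varepsilon^l}{(1+|z|^2)^3},\qquad\psi|_{\partial G}=T.\tag{3.3}$$
The right-hand side is smooth, positive and non-decreasing in $\psi$. By [CKNS], the problem has a unique strictly psh solution, smooth on $\overline G$. It satisfies the first and third conditions of (1.2).

The maximum principle gives
$$T\,k\bigl(|z|^2/R^2\bigr)+(R+1)\bigl(|z|^2-9R^2\bigr)\le\psi\le T.\tag{3.4}$$
Indeed, the function on the left is non-positive on $B_R$ and has determinant at least $(R+1)^2$, so it is a subsolution.

For fixed $R$ and $T$, the solution depends continuously on $\varepsilon$ in the uniform norm. To see this, note that adding $s(|z|^2-9R^2)$, with $s>0$, increases its determinant by at least $s^2$. The result is a subsolution for all sufficiently close values of $\varepsilon$.

Thus $L(\varepsilon):=-\sup_B\psi$ is continuous. By (3.4), $L(\varepsilon)\le1/\varepsilon_1$, where $\varepsilon_1:=(9R^2(R+1))^{-1}$. We may assume $\varepsilon_1<\varepsilon_0$.

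**3.4.** We claim that, *if $T$ is sufficiently large in terms of $R$, no $\varepsilon\in[\varepsilon_1,\varepsilon_0]$ satisfies*
$$\frac1{2\varepsilon}<L(\varepsilon)\le\frac1\varepsilon.\tag{3.5}$$

Suppose (3.5) holds. Proposition 1.5 provides $A_1,A_2$, and we define $\varrho,Q,q,J$ as in 2.4. Put
$$\hat\psi:=\psi+\tfrac34w+l\log\frac1\varepsilon,\qquad S:=\{z\in\overline B_{2R}:q(z)\ge\hat\psi(z)\}.$$
We shall bound $\int_SJ$ in two incompatible ways.

*The set $S$ avoids the boundary.* In this paragraph $c_R$ denotes constants depending on $R$, but not on $T$ or on $\varepsilon\in[\varepsilon_1,\varepsilon_0]$. Since $w\le\delta T$, (1.3) gives
$$|A_j|+|dA_j|\le c_Re^{\delta T/2}\quad\text{on }B_{5R/2}.$$
Hence $Q$ and $|\xi|$ are at most $c_Re^{\delta T}$ there. The last assertion of Lemma 2.2 gives $\varrho\le c_Re^{\delta T}$ near $\overline B_{2R}$. On $\partial B_{2R}$ we therefore have
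$$q\le\tfrac34\delta T+c_R,\qquad\hat\psi\ge k(4)\,T-c_R,$$
the second inequality by (3.4). For small $\varepsilon_0$ we have $\delta\le k(4)$. So $q<\hat\psi$ on this sphere once $T$ is large.

From now on all constants are again independent of $R$ and $T$.

*The upper bound.* Put $v:=Q\,|P|^{2\varepsilon-2}e^{-w}$. By (1.3), $\int_Gv\lesssim1/\varepsilon$. Almost everywhere on $S$,
$$e^\psi|P|^{2\varepsilon-2}\le\varepsilon^le^{q-3w/4}|P|^{2\varepsilon-2}=\varepsilon^lv^{3/4}J^{1/4}\le\varepsilon^l(v+J).$$
Also $D(\hat\psi)=(1+3\delta/4)^2D(\psi)\le2D(\psi)$. Lemma 2.5, fact (D) and equation (3.3) give
$$\frac18\int_SJ\le\int_SD(\hat\psi)\le2\varepsilon^l\Bigl(\int_SJ+O(1/\varepsilon)\Bigr).$$
The middle integral is finite, so we may absorb the first term on the right. This yields
$$\int_SJ\lesssim\varepsilon^{l-1}=\varepsilon^{M+4}.\tag{3.6}$$

*The lower bound.* On $B$ we have $|A_j|\lesssim\varepsilon^{-1/2}$, while $\sup_\Sigma|A_j|\gtrsim1$. For small $\varepsilon_0$, the definition of $M_0$ applies to $g_j:=\log|A_j|/\log(1/\varepsilon)$. It gives a point $p\in\Sigma'$ with
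$$|A_1A_2(p)|\ge\varepsilon^{M_0},\qquad|A_1(p)|\ge\varepsilon^{M_0+1}.$$
By Lemma 2.5, $e^{4q(p)}\gtrsim\varepsilon^{4M_0+4}$. Hence $e^{4q(p)}\ge\varepsilon^M$.

Let $B'\subset B$ be the unit ball about $p$. By (3.5), on $B'$ we have
$$\hat\psi\le-\frac1{2\varepsilon}+l\log\frac1\varepsilon\le M\log\varepsilon.$$
Thus $e^{4q}\le\varepsilon^{4M}$ on $B'\setminus S$. Moreover, $J=e^{4q}Q^{-3}|P|^{2\varepsilon-2}\gtrsim\varepsilon^3e^{4q}$ on $B'$. The function $e^{4q}$ is psh, so the mean value inequality gives
$$\int_SJ\gtrsim\varepsilon^3\bigl(\varepsilon^M-\varepsilon^{4M}\bigr).$$
For small $\varepsilon_0$ this contradicts (3.6), and the claim follows.

**3.5.** For each $R$ fix such a $T$. The continuous function $\varepsilon L(\varepsilon)$ is at most 1 at $\varepsilon_1$ and avoids the interval $(1/2,1]$. Therefore $L(\varepsilon_0)\le1/\varepsilon_0$.

Set $\varepsilon:=\varepsilon_0$, which does not depend on $R$. Let $\psi_R$ be the solution of (3.3), and let $A_{j,R}$ be the functions given by Proposition 1.5.

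By (B), the $\psi_R$ are locally uniformly bounded above, and their suprema on $B$ are bounded below. Along a sequence $R\to\infty$ they converge in $L^1_{\rm loc}$ and a.e. to a psh function $\psi$. By (A) and Fatou's lemma, $\psi$ satisfies (3.1).

By (1.3), the $A_{j,R}$ are locally uniformly bounded. Their limits along a subsequence are non-zero on $\Sigma$ and satisfy (3.2), again by Fatou's lemma. $\square$

## 4. Invariant functions

**4.1.** In this section $\Phi$ is an automorphism of $\mathbb C^2$ fixing every point of $C$.

Let $X$ be $\mathbb C^2$ or the complement of a $\Phi$-invariant curve not containing $C$. Call a function $f$ on $X$ *automorphic* if $f\circ\Phi=f+2\operatorname{Re}g$ for some entire function $g$. For example, $\log|P|$ is automorphic.

For psh $f$, let $\mathcal H(f)$ be the Hilbert space of holomorphic functions $F$ on $X$ with $\int_X|F|^2e^{-f}<\infty$. Let $\mathcal H^0(f)$ be the orthogonal complement of the closed subspace of functions vanishing on $C\cap X$. Orthogonal projection onto $\mathcal H^0(f)$ does not change the restriction of a function to $C\cap X$.

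**4.2. Lemma.** *Let $f$ be psh and automorphic. There is a zero-free entire function $u$ such that $F\circ\Phi=uF$ for all $F\in\mathcal H^0(f)$. For each such $F$, the measure $|F|^2e^{-f}dV$ is $\Phi$-invariant.*

**4.3. Proof.** We may assume $\mathcal H^0(f)\ne0$. Put $v:=e^{-g}\det\Phi'$. By the change of variables formula, $\mathcal UF:=v\cdot(F\circ\Phi)$ is a unitary operator on $\mathcal H(f)$. It maps the subspace of functions vanishing on $C$ onto itself, so it preserves $\mathcal H^0(f)$.

For $p\in C\cap X$, the evaluation functional satisfies $\mathrm{ev}_p\circ\mathcal U=v(p)\,\mathrm{ev}_p$. It is non-zero for $p$ in a non-empty open subset of $C$, and there $|v(p)|=1$. As $C$ is irreducible, $v$ equals a constant $v_0$ of modulus 1 on $C$.

For $F\in\mathcal H^0(f)$, the function $\mathcal UF-v_0F$ lies in $\mathcal H^0(f)$ and vanishes on $C$. Hence it is zero. Both assertions follow, with $u=v_0/v$. $\square$

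**4.4.** We need the following case of the Ohsawa–Takegoshi–Manivel theorem [De]. Singular weights are admitted by the usual regularization.

*Let $X'\subset\mathbb C^2$ be pseudoconvex, and suppose $dP\ne0$ on $Y:=C\cap X'$. Let $f_0$ and $\chi$ be psh on $X'$, with $\chi$ smooth and $|P|^2e^{-\chi}$ bounded. Then every holomorphic function $F_0$ on $Y$ with*
$$\int_Y|F_0|^2e^{-f_0-\chi}\,|dP|^{-2}\,dA<\infty\tag{4.1}$$
*extends to a holomorphic function $F$ on $X'$ with $\int_{X'}|F|^2e^{-f_0-2\chi}<\infty$.*

**4.5. Theorem.** *i) Near each point of $C$ outside a discrete set, there is a local determining function $y$ of $C$ such that $y\circ\Phi=\lambda y$, with a constant $\lambda$ of modulus 1.*

*ii) There exist $\Phi$-invariant meromorphic functions $h_1,\dots,h_n$ on $\mathbb C^2$ whose restrictions to $C_{\rm reg}$ embed a neighbourhood of a handle into $(\mathbb{CP}^1)^n$.*

**4.6. Proof.** Take $\varepsilon,\delta,\psi,A_1,A_2$ from Theorem 3.1. Let $\Psi$ be the upper semicontinuous regularization of the supremum of all psh solutions of (3.1) on $\mathbb C^2$. By (B), $\Psi$ is psh, and $\Psi\ge\psi$. The transformation
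$$u\longmapsto u\circ\Phi+\log|\det\Phi'|^2+(\varepsilon-1)\log\Bigl|\frac{P\circ\Phi}{P}\Bigr|^2$$
permutes these solutions. Hence $\Psi$ is automorphic.

The functions $f_j:=(1-j\varepsilon)\log|P|^2+\delta\Psi$ are thus psh and automorphic, and $A_j\in\mathcal H(f_j)$ by (3.2). Replace $A_j$ by its projection onto $\mathcal H^0(f_j)$. By Lemma 4.2, $\log|A_j|$ is automorphic and the measures $|A_j|^2e^{-f_j}dV$ are invariant. So their ratio
$$\gamma:=|P|^{2\varepsilon}\,|A_2/A_1|^2$$
is an invariant function.

Near a point of $C_{\rm reg}$ where $A_1A_2\ne0$, put $y:=P\cdot(A_2/A_1)^{1/\varepsilon}$. Then $|y|^{2\varepsilon}=\gamma$, so $|y\circ\Phi|=|y|$. This proves i).

Define $\sigma,\xi,\varrho$ on $\mathbb C^2$ from the new $A_1,A_2$ as in 2.4. Since $\sigma=PA_1A_2\,\partial\log\gamma$, the map $\Phi$ multiplies $\sigma$, and hence $\xi$, by a zero-free entire function. It therefore maps orbits biholomorphically onto orbits, and $\log\varrho$ is automorphic.

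On the invariant domain $X:=\{A_1A_2\ne0\}$ put
$$\chi:=\log\bigl(|A_1/A_2|^{2/\varepsilon}+|P|^2\bigr)=\frac2\varepsilon\log|A_1/A_2|+\log\bigl(1+\gamma^{1/\varepsilon}\bigr).$$
This function is smooth, psh and automorphic, and $|P|^2e^{-\chi}\le1$. For each integer $m\ge1$, Lemma 4.2 applies on $X$ to the weight
$$f^{(m)}:=m\log\varrho^2+2\chi.$$

On every compact subset of $\mathbb C^2$, the function $e^{-f^{(m)}}$ is bounded below by a positive multiple of $|A_2|^{4/\varepsilon}$. So for $F\in\mathcal H(f^{(m)})$ and an integer $\nu\ge2/\varepsilon$, the product $A_2^\nu F$ is locally square integrable on $\mathbb C^2$, hence entire. It follows that quotients of elements of $\mathcal H^0(f^{(m)})$ are invariant meromorphic functions on $\mathbb C^2$.

It remains to produce enough of them. One of the partial derivatives of $P$, say $\partial_1P$, does not vanish identically on $C$. Put $X':=X\setminus\{\partial_1P=0\}$. Then $Y=C\cap X'$ is the complement of a discrete set in $C_{\rm reg}$, so it contains a handle.

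Take $f_0:=m\log\varrho^2$. The integral (4.1) is, up to a constant factor, the weighted square norm of the 1-form $F_0\,dz_2/\partial_1P$ on $Y$. On $Y$, the function $\chi$ is harmonic, and $\log\varrho^2$ is smooth and strictly subharmonic by Lemma 2.5. Hörmander's theorem on the open Riemann surface $Y$ therefore lets us prescribe the 1-jets of $F_0$ at any two given points, with (4.1) finite, once $m$ is large.

Extend $F_0$ to $X'$ by 4.4. The extension is locally square integrable on $X$, so it belongs to $\mathcal H(f^{(m)})$. Project it onto $\mathcal H^0(f^{(m)})$ and take quotients. We find that invariant meromorphic functions separate the points of $Y$ and provide a local coordinate at each of them. As the handle is compact, finitely many of these functions embed a neighbourhood of it. $\square$

## 5. Applications and related questions

**5.1. Proof of the Main Theorem.** Let $\Phi\ne\mathrm{id}$ fix every point of $C$.

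Suppose first that $\Phi$ has finite order. Passing to a power, we may assume that the order is a prime $p$. The fixed set is a complex submanifold, and $C$ is one of its components. By Smith theory [Bre, Ch. III], the fixed set is acyclic modulo $p$. This contradicts the existence of a handle.

Now suppose that $\Phi$ has infinite order. Take $H:=(h_1,\dots,h_n)$ and $y$ from Theorem 4.5. At a general point of the handle all $h_i$ are holomorphic and, after renumbering, $(h_1,y)$ are local coordinates on $\mathbb C^2$. In these coordinates
$$\Phi(h_1,y)=(h_1,\lambda y).$$
So $\lambda$ is not a root of unity, and every invariant holomorphic germ is independent of $y$. Thus $H$ has rank 1.

Blowing up points locally finitely, we obtain a simply connected surface $W\to\mathbb C^2$ on which $H$ is a holomorphic map to $(\mathbb{CP}^1)^n$. All its non-empty fibres have pure dimension 1.

Let $\mathcal R$ be the set of irreducible germs of analytic curves in $(\mathbb{CP}^1)^n$. The normalizations of their representatives serve as charts, and make $\mathcal R$ a disjoint union of Riemann surfaces. The Hausdorff property holds because two distinct germs at a point have representatives meeting only at that point.

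By Remmert's rank theorem [Ło, Ch. V], $H$ maps each germ of $W$ onto an irreducible curve germ. As $W$ is normal, the map lifts to the normalization of that germ. Hence $H$ lifts to a holomorphic map $\widetilde H:W\to\mathcal R$.

On a neighbourhood of the handle in the strict transform of $C$, the map $\widetilde H$ is injective, hence an open embedding. So the images of the two loops have intersection number $\pm1$ in $\mathcal R$. But both loops are contractible in $W$, a contradiction.

We have proved that $\operatorname{Aut}(\mathbb C^2,C)$ acts faithfully on $\widetilde C$. This Riemann surface has a non-abelian fundamental group, so its automorphism group acts properly discontinuously.

If the genus $g$ is finite, choose a compact subsurface of genus $g$. Each of its images under an automorphism meets it, since otherwise the genus would be at least $2g$. By proper discontinuity the group is finite. $\square$

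**5.2. Corollary.** *Let $Y$ be a connected, locally closed, smooth complex curve of positive genus in $\mathbb C^2$. Two automorphisms of $\mathbb C^2$ which agree on $Y$ are equal.*

**5.3. Proof.** Otherwise $Y$ lies in an irreducible component $C$ of the fixed set of a non-trivial automorphism. Then $Y$ is an open subset of $\widetilde C$, so $C$ has positive genus. This contradicts the Main Theorem. $\square$

**5.4. Corollary.** *Let $\Phi\in\operatorname{Aut}(\mathbb C^2)$ have infinite order, and let $C$ be an irreducible curve preserved by a non-zero power of $\Phi$. If $C$ has finite genus, or contains a periodic point of $\Phi$, then its genus is zero.*

**5.5. Proof.** Suppose the genus is positive. In the first case the stabilizer of $C$ is finite. In the second case some non-zero power of $\Phi$ fixes a point of $\widetilde C$, and point stabilizers of a properly discontinuous action are finite. Either way $\Phi$ has finite order. $\square$

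**5.6. Corollary.** *In the space of effective divisors on $\mathbb C^2$, with the weak topology of currents, those having a component of positive genus form an open dense set. Each of them has an at most countable stabilizer in $\operatorname{Aut}(\mathbb C^2)$.*

**5.7. Proof.** Smooth algebraic curves of degree at least 3 with smooth projective closure are dense, which gives density.

For openness, choose a handle away from the other components, and a holomorphic tube $\Sigma'\times\Delta$ about it meeting the divisor only in $\Sigma'\times\{0\}$. By [Sh, §§1 and 3], after a slight shrinking every nearby divisor is given in this tube by a Weierstraß polynomial of positive degree. The normalization of its support there is a finite branched covering of $\Sigma'$. The pull-backs of $\varphi_1,\varphi_2$ are closed and compactly supported, and their product has non-zero integral. So some component has positive genus.

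Finally, a divisor has at most countably many components, and the stabilizer of a component of positive genus is at most countable by the Main Theorem. $\square$

**5.8.** We end with the limits of the result.

1) Finiteness fails in infinite genus. The curve $e^x+e^y=1$ has infinite genus and is preserved by the translation lattice $(2\pi i\mathbb Z)^2$.

2) The statement is special to dimension two. For every $P$, the automorphism $(z,t)\mapsto(z,t+P(z))$ of $\mathbb C^3$ fixes the hypersurface $C\times\mathbb C$ pointwise.

3) On other Stein surfaces there are two evident sources of fixed curves of positive genus. One is deck transformations of cyclic coverings. The other is fibrewise maps of surfaces such as $C\times\mathbb C$. It is natural to ask whether an automorphism of infinite order which fixes such a curve always preserves each fibre of a meromorphic map to a Riemann surface. Our argument does not decide this, since Lemma 1.2 uses both a global determining function and the topology of $\mathbb C^2$.

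4) We describe the symmetries of an embedded curve, and say nothing about the existence of embeddings. In particular, the question whether every open Riemann surface embeds properly in $\mathbb C^2$ is not settled here.
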